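# Hyperbolic embedding and purity for moduli of stable varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every equisingular stratum of the moduli stack of stable pairs is hyperbolically embedded in the KSBA compactification. For smooth fibres this answers a question of Deng–Lu–Sun–Zuo. We deduce a purity theorem in all dimensions: an equisingular family over the complement of a normal crossing divisor has stable reduction after extracting roots of the boundary, with no blowing up of the base. We also prove Kobayashi hyperbolicity for moduli of polarized manifolds with semiample canonical bundle, the pointed Shafarevich conjecture of Javanpeykar–Sun–Zuo, and Park's conjecture on Whitney equisingular stable families. The main tool is a Schwarz lemma for pluricanonical forms whose constants depend only on the dimension.

## 1. Introduction

### 1.1. Setting

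We work over $\mathbb C$, and $\Delta$ is the unit disc. A *stable pair* is a projective semi-log-canonical (slc) pair $(X,B)$ with rational coefficients and $K_X+B$ ample.

Throughout, $\mathcal M$ is a reduced proper Deligne–Mumford stack with a family $f:(\mathcal X,\mathcal B)\to\mathcal M$ of stable pairs [Ko], in which each isomorphism class occurs only finitely often. Examples are:

- the reduced KSBA moduli stacks;
- Birkar's reduced stacks of stable minimal models $(X,B),A$ [Bi2], with the pairs $(X,B+aA)$ for small $a>0$;
- any projective base of a stable family with finite moduli map.

The coarse space $M$ of $\mathcal M$ is projective. A holomorphic map $\gamma:V\to\mathcal M$ gives a family $(X,B)\to V$ and a coarse map, always denoted $g:V\to M$. We write $W\subset X$ for the union of $\operatorname{Supp}B$ and the singular loci of the fibres.

**Definition 1.1.** The map $\gamma$ is *equisingular* if, locally on $V$, one of the following holds.

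**(T)** The pair of spaces $(X,W)$ is topologically trivial over $V$.

**(R)** The family is pulled back from an algebraic family over a reduced base $S$ that has a log smooth model. This means a smooth projective $Y\to S$, a relative simple normal crossing (snc) divisor $D$, and an $S$-isomorphism between fibrewise dense open subsets of $Y$ and $X_S$, such that the log pluricanonical forms of each $(X_p,B_p)$ are regular on $Y_p\setminus D_p$.

Both conditions are preserved by holomorphic base change and by fibre powers. Smooth families with $B=0$ satisfy both. Whitney equisingular families satisfy (T), by Thom's isotopy lemma. Shentu's strictly birationally admissible families [Sh] satisfy (R): separate the components of the snc model and add the double locus to its boundary. By generic resolution and Noetherian induction, $\mathcal M$ is a finite union of locally closed equisingular substacks, which we call *equisingular strata*.

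### 1.2. Results

An open subset $U$ of a compact complex space $\overline U$ is *hyperbolically embedded* if any two distinct points of $\overline U$ have neighbourhoods whose intersections with $U$ are at positive Kobayashi distance in $U$. This implies that $U$ is Kobayashi, Picard, Borel and Brody hyperbolic.

**Theorem A (hyperbolic embedding).** *Fix a Fubini–Study metric on $M$. There is a constant $C$ such that*
$$\|g'(0)\|\le C\qquad\text{for every equisingular }\gamma:\Delta\to\mathcal M .$$
*Consequently, let $U\to\mathcal M$ be an equisingular morphism from a variety, and let $\overline U$ be a compactification on which the coarse map extends to a finite morphism. Then $U$ is hyperbolically embedded in $\overline U$.*

This is the analogue of Borel's theorem for the Baily–Borel compactification [Bo]. For smooth fibres it answers [DLSZ, Question 1.2], where finiteness of the moduli map is an implicit hypothesis.

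**Theorem B (extension and purity).** *Let $V$ be a complex manifold, $\Sigma$ an snc divisor, and $Z$ a closed analytic subset of codimension at least two. Let $\gamma:V\setminus(\Sigma\cup Z)\to\mathcal M$ be equisingular.*

1. *The coarse map extends to a holomorphic map $V\to M$.*
2. *Locally on $V$, the family extends to a stable family after taking $e$-th roots of the equations of the components of $\Sigma$. The integer $e$ depends only on $\mathcal M$.*
3. *If the family extends to a stable family across a dense open subset of $\Sigma$, for example if $\Sigma=\emptyset$, then it extends to a stable family over $V$.*

*Moreover, every holomorphic map from a normal variety to an equisingular stratum is algebraic as a map to the stack.*

For algebraic families of smooth curves, (3) is due to Moret-Bailly [MB] and de Jong–Oort [dJO].

Next let $P_h$ be Viehweg's coarse moduli space of polarized manifolds with semiample canonical bundle and Hilbert polynomial $h$. Polarizations are taken up to numerical equivalence.

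**Theorem C.** *Let $\mathcal S$ be a reduced separated Deligne–Mumford stack of finite type with quasi-projective coarse space $S\subset\mathbb P^l$. Suppose it carries a smooth projective family of polarized manifolds with semiample canonical bundle, with $S\to P_h$ quasi-finite. For every compact $K\subset S$ there is $C_K$ such that $\|g'(0)\|\le C_K$ for all holomorphic $\gamma:\Delta\to\mathcal S$ with $g(0)\in K$.*

*In particular, every quasi-projective variety carrying such a family is Kobayashi hyperbolic.*

This settles the Kobayashi form of [VZ2, Question 0.2]. The base may be singular and the Kodaira–Spencer map may degenerate.

**Corollary D.**

1. *Let $U$ be a quasi-projective variety as in Theorem C, or one with a quasi-finite equisingular morphism to $\mathcal M$. For every smooth connected pointed algebraic curve $(C,c)$ and every $x\in U$, only finitely many morphisms $C\to U$ send $c$ to $x$.*
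2. *A smooth quasi-projective variety with a generically finite equisingular morphism to $\mathcal M$ is of log general type.*

Part (1) proves the pointed Shafarevich conjecture [JSZ, Conjecture 1.5]. The convention on numerical equivalence is needed there, since otherwise a Picard variety would be a possible base. Part (2) proves [Pa, Conjecture 1.5] for KSBA stable families, under the weaker hypothesis (T).

### 1.3. Previous results

*Smooth fibres.* Viehweg–Zuo [VZ2] proved Brody hyperbolicity for moduli of canonically polarized manifolds. Kobayashi hyperbolicity in that case is due to To–Yeung [TY] for effectively parametrized families; see also [BPW], and [Sc] for the orbifold statement. Deng [De] extended the To–Yeung theorem to minimal manifolds of general type. For semiample canonical bundle he proved Brody hyperbolicity, and Kobayashi hyperbolicity modulo a proper closed subset. Deng–Lu–Sun–Zuo [DLSZ] proved the big Picard theorem and *meromorphic* extension from punctured polydiscs. They offered these as evidence for hyperbolic embeddability.

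*Singular fibres and pairs.* Shentu [Sh] proved Picard, Borel and Brody hyperbolicity for schemes quasi-finite over an admissible stratum. His statements for the strata themselves depend on a uniformisability conjecture. We do not decide that conjecture; Theorems A and B apply to the stacks without it. Bases of maximal variation were known to be of log general type for smooth families [CP, PS], for log smooth families [WW], and for Whitney equisingular families with Gorenstein rational singularities [Pa].

*Pointed families.* Finiteness was known with sufficiently many marked points [JSZ], and with one marked point outside an exceptional locus [JLSZ].

### 1.4. Method

We use the cyclic covers and iterated Higgs fields of Viehweg–Zuo [VZ1, VZ2], and Viehweg's fibre product trick. Curvature inequalities for consecutive iterates appear in [TY, Sc, BPW, De]. The use of non-characteristic Hodge modules in §4 follows an idea of [PS, Pa].

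Earlier proofs build a Finsler metric from the Kodaira–Spencer iterates, and lose information where that metric degenerates. We instead estimate the norm of the pluricanonical form itself (§2). For suitable forms this norm has uniform upper and lower bounds on the whole compactified moduli space (§§3 and 5).

## 2. A Schwarz lemma for pluricanonical forms

Write $\Box=\partial^2/\partial t\,\partial\bar t$, and let $\mathrm M_r(v)$ be the mean of $v$ over $|t|=r$. For $s=F\,(dz_1\wedge\dots\wedge dz_n)^q$, put $|s|^{2/q}=|F|^{2/q}\prod_j i\,dz_j\wedge d\bar z_j$.

Let $X\to\Delta$ be proper and flat, with $X$ reduced of pure dimension $n+1$. Let $X^\circ\subset X$ be the complement of a nowhere dense analytic subset, and assume it is smooth over $\Delta$. We identify $K_{X^\circ/\Delta}$ with $K_{X^\circ}$ using $dt$. For $s\in H^0(X^\circ,K_{X^\circ/\Delta}^q)$, set
$$u(t)=\int_{X_t^\circ}|s|^{2/q}.$$
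By Fatou's lemma, $u$ is lower semicontinuous.

**Definition 2.1.** The form $s$ is *tame* if every point of $\Delta$ has a neighbourhood $U$ with the following data:

- a manifold $Y$, projective over $U$, and bimeromorphic over $U$ to the union of the components of $X_U$ on which $s\not\equiv0$;
- an snc divisor $D=\sum D_i$ on $Y$;
- a line bundle $\mathcal L=K_Y(\sum a_iD_i)$, with integers $a_i\le1$.

We require:

(a) $s$ extends to a section of $\mathcal L^q$ that vanishes along $D$;

(b) $\mathbb H^{n+1}\big(Y,(\Omega_Y^\bullet(\log D)\otimes\mathcal L^{-1},\,dt\wedge)\big)=0$.

If $Y\to U$ is smooth and $D$ is relatively snc, then (b) is automatic. Indeed $dt$ is then a nowhere vanishing section of $\Omega^1_Y(\log D)$, so the complex is exact. In particular, every holomorphic relative pluricanonical form on a smooth projective family is tame.

**Theorem 2.2.** *Let $s$ be tame, and let $v$ be a subharmonic function on $\Delta$ with $\log u+v\le0$. Then for $0<r<1$,*
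$$\log u(0)+\mathrm M_r(v)\le n\log\frac1{1-r^2}+\log\binom{2n}{n}.$$

The coefficient $n$ is optimal. On the $n$-th fibre power of the universal elliptic curve over $\Delta$ one can take $u=(1-|t|^2)^n$ and $v=-\log u$.

**Lemma 2.3.** *If $s$ is tame, there are a closed discrete set $E\subset\Delta$ and smooth functions $u_0,\dots,u_n\ge0$ on $\Delta\setminus E$ with the following properties.*

1. *$u_0=u$, and each $u_k$ is bounded near each point of $E$.*
2. *Wherever $u_k>0$, the functions $u_0,\dots,u_{k-1}$ are positive and*
$$\Box\log u_k\ge\frac{u_k}{u_{k-1}}-\frac{u_{k+1}}{u_k}.\tag{2.1}$$

*Here $u_{n+1}=0$, and the first term is omitted for $k=0$.*

*Proof.* **The cover.** Work over a small disc $U$ as in Definition 2.1, shrinking it when necessary. Let $p:Z\to Y$ be a resolution of the degree $q$ cyclic cover defined by $s$, with $p^{-1}(D)$ snc. The manifold $Z$ may be disconnected. It is projective over $U$, so we may fix a Kähler metric on it. The tautological section $\tau$ of $p^*\mathcal L$ satisfies $\tau^q=p^*s$, so it vanishes on $p^{-1}(D)$.

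Logarithmic forms pull back to logarithmic forms, which have at most simple poles. Hence $\beta\mapsto\tau\,p^*\beta$ sends sections of $\Omega_Y^j(\log D)\otimes\mathcal L^{-1}$ to holomorphic $j$-forms on $Z$.

The inclusion $\mathcal L\subset K_Y(D)$ is a section $\xi$ of $\Omega^{n+1}_Y(\log D)\otimes\mathcal L^{-1}$. By (b) and the Dolbeault resolution,
$$\xi=(\bar\partial+dt\wedge)\sum_{k=0}^n\beta_k,$$
where $\beta_k$ is a smooth $(0,k)$-form with values in $\Omega_Y^{n-k}(\log D)\otimes\mathcal L^{-1}$. Thus $\alpha_k=\tau\,p^*\beta_k$ is a smooth $(n-k,k)$-form on **all** of $Z$, and
$$(dt\wedge\alpha_0)^q=p^*s,\qquad \bar\partial\alpha_k=-dt\wedge\alpha_{k+1},\tag{2.2}$$
with $\alpha_{n+1}=0$.

**The functions.** Remove from $U$ a finite set $E$, outside which $Z\to U$ is smooth and $Y\dashrightarrow X_U$ is fibrewise bimeromorphic onto its image. By (2.2), $\alpha_k$ defines a holomorphic section $\eta_k$ of the Hodge bundle with fibre $H^k(Z_t,\Omega^{n-k}_{Z_t})$.

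Let $\theta$ be the Higgs field evaluated on $\partial/\partial t$. By Griffiths' theorem it is, up to sign, the connecting homomorphism of
$$0\to\Omega^{j-1}_{Z/U}\xrightarrow{dt\wedge}\Omega_Z^j\to\Omega^j_{Z/U}\to0 .$$
So (2.2) gives $\theta\eta_k=\pm\eta_{k+1}$. The class $\eta_0$ is primitive, and primitive cohomology is a subvariation. Hence every $\eta_k$ is primitive. Define
$$u_k=\frac1q\Big|\int_{Z_t}\eta_k\cup\overline{\eta_k}\Big| .$$
This is the squared Hodge norm of $\eta_k$, normalized so that $u_0=u$.

**Boundedness.** By the Hodge–Riemann relations, $u_k(t)$ is a fixed multiple of the squared $L^2$ norm of the harmonic representative of $\eta_k(t)$. That representative minimizes the norm in its Dolbeault class. Therefore
$$u_k(t)\le C\sup_{Z_t}|\alpha_k|^2\cdot\operatorname{vol}(Z_t).$$
The volume is constant on $U\setminus E$, and $\alpha_k$ is smooth on $Z$. This proves (1).

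**Curvature.** Griffiths' formula reads $\langle\Theta e,e\rangle=|\theta e|^2-|\theta^*e|^2$. Where $\eta_k\ne0$ it gives
$$\Box\log u_k\ge\frac{|\theta^*\eta_k|^2-u_{k+1}}{u_k}.$$
For $k\ge1$ we have $u_k^2=|\langle\theta^*\eta_k,\eta_{k-1}\rangle|^2\le|\theta^*\eta_k|^2u_{k-1}$. This proves (2).

**Gluing.** Any two choices of $Z$ are bimeromorphic, compatibly with the root of $s$. So they are locally dominated by a third. Off a discrete set, pullback to the third commutes with $\theta$ and preserves $\eta_0$ and cup products. Thus the $u_k$ do not depend on the choices, and they glue over a locally finite cover of $\Delta$. ∎

*Proof of Theorem 2.2.* We may assume $u(0)>0$. For $0<R\le1$ put $\rho_R=R^2/(R^2-|t|^2)^2$, so that $\Box\log\rho_R=2\rho_R$. Given $c_1,\dots,c_n>0$, put $c_0=c_{n+1}=0$ and
$$w_k=\frac{u_k}{c_1\cdots c_k\,\rho_R^k},\qquad 0\le k\le n.$$
Suppose $w_k=\max_jw_j>0$ at some point. There $u_{k+1}/u_k\le c_{k+1}\rho_R$, and $u_k/u_{k-1}\ge c_k\rho_R$ if $k\geq1$. So at that point (2.1) gives
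$$\Box\log w_k\ge(c_k-c_{k+1}-2k)\rho_R.\tag{2.3}$$
The inequality is strict if $k\ge1$ and $w_k>w_{k-1}$. We use this with two choices of constants.

**Step 1.** Take $R<1$ and $c_k=b_k:=(n+k)(n+1-k)$ for $k\geq1$. Then $b_k-b_{k+1}=2k$ for $1\le k\le n$. Consider the upper semicontinuous function
$$\Phi=\max\big(0,\ v+\max_k\log w_k\big)\quad\text{on }\{|t|<R\}\setminus E.$$
Where $\Phi=0$, the local sub-mean inequality is trivial.

At a point where $\Phi>0$, let $k$ be the smallest index attaining the maximum. Then $k\ge1$, because $v+\log u_0\le0$. By the strict form of (2.3), $v+\log w_k$ is subharmonic near that point. It lies below $\Phi$ and equals $\Phi$ at the point. So the local sub-mean inequality holds there too, and $\Phi$ is subharmonic.

By Lemma 2.3(1), $\Phi$ extends subharmonically across $E$. It vanishes near $|t|=R$, since $w_k\to0$ there for $k\ge1$. By the maximum principle, $\Phi=0$. Letting $R\to1$ and writing $\rho=\rho_1$, we get
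$$u_k\le b_1\cdots b_k\,\rho^ke^{-v}.\tag{2.4}$$

**Step 2.** Take $R=1$ and $c_k=k(n+1-k)$. Then $c_k-c_{k+1}-2k=-n$ for $0\le k\le n$. Put
$$\Psi=\max_k\log w_k+n\log\frac1{1-|t|^2}.$$
The last term has $\Box$ equal to $n\rho$. By (2.3) and the argument of Step 1, $\Psi+\varepsilon|t|^2$ is subharmonic off $E$ for every $\varepsilon>0$. So $\Psi$ is subharmonic off $E$, and it extends subharmonically to $\Delta$.

Since $b_1\cdots b_k/(c_1\cdots c_k)=\binom{n+k}{k}$, inequality (2.4) gives
$$\log u\le\Psi\le-v+\log\binom{2n}n+n\log\frac1{1-|t|^2}\quad\text{off }E.$$
Semicontinuity of $u$ and $\Psi$ gives $\log u(0)\le\Psi(0)$, even if $0\in E$. The theorem follows from $\Psi(0)\le\mathrm M_r(\Psi)$. ∎

## 3. Uniform bounds for fibre integrals

Let $f':(X',\Sigma')\to(T,\Sigma)$ be a toroidal morphism of smooth varieties with snc boundaries, of relative dimension $n$. Put $d=\dim T$. At $x\in X'$ and at its image, choose algebraic local parameters with
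$$\Sigma'=\{z_1\cdots z_a=0\},\qquad\Sigma=\{t_1\cdots t_b=0\}.$$
For $i\le a$ put $o_i=(\operatorname{ord}_{z_i}t_j)_{j\le b}$. Let $\Omega$ be a local generator of the relative logarithmic canonical bundle.

**Lemma 3.1.** *Suppose $J\subset\{1,\dots,a\}$ and the vectors $o_i$, $i\in J$, are linearly independent. Then $x$ has a Euclidean neighbourhood $N$ such that, for every $\varepsilon>0$,*
$$\sup_{t\notin\Sigma}\int_{X'_t\cap N}\ \prod_{i\le a,\ i\notin J}|z_i|^\varepsilon\,|\Omega|^2<\infty.$$

*Proof.* Put $\zeta_i=dz_i/z_i$ for $i\le a$ and $\zeta_i=dz_i$ for $i>a$. Express the pullback of the analogous basis of $\Omega^1_T(\log\Sigma)$ in terms of the $\zeta_i$. The resulting $d\times(n+d)$ matrix has rank $d$ at $x$, because $f'$ is toroidal. For $i\le a$, its $i$-th column at $x$ is $(o_i,0)$.

Extend $J$ to a set $J'$ indexing $d$ independent columns. Then we may take $\Omega=\bigwedge_{i\notin J'}\zeta_i$. On a Zariski neighbourhood of $x$, the algebraic map $(f',(z_i)_{i\notin J'})$ to $T\times\mathbb A^n$ is étale off $\Sigma'$. So its fibres there have bounded cardinality. The integrals are therefore bounded by a constant times the Lebesgue integral of $\prod_{i\le a,\,i\notin J'}|z_i|^{\varepsilon-2}$ over a polydisc in $\mathbb C^n$. This is finite. ∎

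Now let $f:(X,B)\to T$ be a family of stable pairs over a reduced projective scheme. Suppose $L=\mathcal O(q(K_{X/T}+B))$ is a line bundle, and give it a continuous metric. If $e$ is a local generator of $L$, the measure
$$\mu_t=|e|^{2/q}/\|e\|^{2/q}$$
on $X_t\setminus W$ is independent of $e$. Let $H$ be a line bundle on $T$ with a continuous metric.

**Proposition 3.2.** *If $s\in H^0(X,L\otimes f^*H)$ vanishes at every point of $W$, then for every $\varepsilon>0$,*
$$\sup_{t\in T}\int_{X_t\setminus W}\|s\|^\varepsilon\mu_t<\infty.$$

*Proof.* The integral is lower semicontinuous in $t$, so it suffices to bound it on a dense Zariski open set. We may therefore assume $T$ irreducible, modify $T$ birationally, and treat separately each component $X_1$ of $X$ on which $s\not\equiv0$.

Apply weak toroidalization [ADK, Theorem 1.1] to $X_1\to T$ and the subset $\{s=0\}$. Replace $T$ by the resulting modification, and the stable family by its pullback. We obtain a toroidal morphism $(X',\Sigma')\to(T,\Sigma)$ of smooth projective varieties and a morphism $\pi:X'\to X$, birational onto a component. Off $\Sigma'$, the map $\pi$ is an open embedding and $\pi^*s$ has no zeros.

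By local stability, $(X,B+f^*\Sigma)$ is slc [Ko, Theorem 4.54 and Corollary 4.55]. Hence
$$K_{X'}+\Sigma'=\pi^*(K_X+B+f^*\Sigma)+\sum A_iE_i,\qquad A_i\ge0,$$
where the $E_i$ are the components of $\Sigma'$. Let $m_i\ge0$ be the order of $\pi^*s$ along $E_i$, as a section of $\pi^*(L\otimes f^*H)$. Near $x\in X'$, with $E_i=\{z_i=0\}$, the integrand is at most
$$C\prod_{i\le a}|z_i|^{2A_i+\varepsilon m_i}|\Omega|^2 .$$
Let $J=\{i\le a:A_i=m_i=0\}$. By Lemma 3.1 and compactness of $X'$, it remains to show that the $o_i$, $i\in J$, are independent.

Let $y$ be the generic point of the component of $\bigcap_{i\in J}E_i$ through $x$. Then $\pi^*s$ does not vanish at $y$, so $\pi(y)\notin W$. Thus near $\pi(y)$ the map $f$ is smooth, $B=0$, and $f^*\Sigma$ is snc. Since $A_i=0$ for $i\in J$, the map
$$\pi^*\Omega_X^1(\log f^*\Sigma)\longrightarrow\Omega^1_{X'}(\log\Sigma')$$
has invertible determinant at $y$. Its composite with the residue map to $k(y)^J$ is therefore surjective. Regular forms have residue zero, and $dt_j/t_j$ has residue $(\operatorname{ord}_{z_i}t_j)_{i\in J}$. So the matrix with columns $o_i$, $i\in J$, has rank $|J|$. ∎

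The proposition also holds over $\mathcal M$, because $\mathcal M$ has a finite surjective cover by a reduced projective scheme. It applies to all fibre powers of the family, since products of stable pairs are stable.

## 4. Equisingularity implies tameness

**Proposition 4.1.** *On any fibre power of the family over $\mathcal M$, let $s$ be a section as in Proposition 3.2. Let $\gamma:\Delta\to\mathcal M$ be equisingular, and trivialize $\gamma^*H$. Then $\gamma^*s$ is tame.*

*Proof.* Work over a small disc $U$. Write $X\to U$ and $s$ for the pullbacks, and put $X^\circ=X\setminus W$.

**Case (R).** Pull back the log smooth model to get $(Y,D)\to U$, and take $\mathcal L=K_Y(D)$. Condition (b) is automatic.

The form $s$ is meromorphic on $Y$. It is holomorphic on a fibrewise dense open set, so it has no vertical poles. On a general fibre it is regular off $D$, and $|s|^{2/q}$ is integrable by Proposition 3.2. So its poles lie in $D$ and have order less than $q$. This is (a).

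**Case (T).** Take a projective log resolution $\pi:Y\to X$ that is an isomorphism over $X^\circ$, with $D=\pi^{-1}(W)$ snc. Write $\pi^*L=K_Y^q(\sum c_iD_i)$ and set
$$\mathcal L=K_Y\Big(\sum\lceil c_i/q\rceil D_i\Big).$$
Then $\mathcal L^q=\pi^*L(\sum r_iD_i)$ with $0\le r_i<q$. Since $s$ vanishes on $W$, condition (a) holds.

By Proposition 3.2, $\|s\|^\varepsilon\mu_t\wedge i\,dt\wedge d\bar t$ is locally integrable on $Y$ for every $\varepsilon>0$. This forces $c_i\le q$ on every component where $s\not\equiv0$. So on those components $\mathcal L$ has the form required in Definition 2.1.

For (b) it suffices to prove
$$R\pi_*\big(\Omega_Y^\bullet(\log D)\otimes\mathcal L^{-1},\,dt\wedge\big)=0,\tag{4.1}$$
since this passes to any union of components of $Y$.

The statement (4.1) is local on $X$. So assume that $L$ is trivial and that $X$ is closed in a polydisc $P$ on which $t$ is a coordinate. Then $\mathcal L^q=\mathcal O(\sum r_iD_i)$. Hence $\mathcal L^{-1}$ is Deligne's canonical extension, with residues $r_i/q\in[0,1)$, of a rank one local system $\mathbb L$ on $X^\circ$ with finite monodromy. Put $\mathcal G=Rj_*\mathbb L$, where $j:X^\circ\to P$ is the inclusion.

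By (T), $\mathcal G$ is locally, in a topological trivialization, a pullback from one fibre. Therefore its vanishing cycles $\phi_{t-c}\mathcal G$ are zero for every $c$. For any complex constructible complex, Massey's theorem [Ma, §3] states that
$$\bigcup_c\operatorname{supp}\phi_{t-c}\mathcal G=\{x:dt_x\in\operatorname{SS}(\mathcal G)\},$$
where $\operatorname{SS}$ is the microsupport. So the graph of $dt$ misses $\operatorname{SS}(\mathcal G)\subset T^*P$.

We now use two theorems of Saito. They apply because $\mathbb L$ is a summand of the complexification of a rational local system with finite monodromy.

- The filtered $\mathcal D_Y$-module of the $*$-extension of $\mathbb L$ across $D$ is resolved by $\Omega_Y^\bullet(\log D)\otimes\mathcal L^{-1}\otimes\mathcal D_Y$ [Sa, Proposition 3.11].
- Its direct image under the projective map $Y\to P$ is strict [Sa, Theorem 2.14].

Consequently the cohomology sheaves of
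$$R\pi_*\big(\Omega_Y^\bullet(\log D)\otimes\mathcal L^{-1}\otimes\pi^*\operatorname{Sym}T_P\big),$$
with differential given by the tautological one-form, are the associated graded modules of the direct image $\mathcal D_P$-modules. They are thus supported in $\operatorname{SS}(\mathcal G)$. The derived restriction of this complex to the graph of $dt$ is therefore zero. By the projection formula, that restriction is the complex in (4.1). ∎

## 5. Proof of Theorem A

Write a holomorphic map $g:\Delta\to\mathbb P^l$ as $[F]$, with $F:\Delta\to\mathbb C^{l+1}\setminus\{0\}$ holomorphic. With the normalization $\|g'\|=\|F\wedge F'\|/\|F\|^2$, we have
$$\log\big(r^2\|g'(0)\|^2\big)\le\mathrm M_r(\log\|F\|^2)-\log\|F(0)\|^2 .\tag{5.1}$$
To see this, arrange $F(0)=(1,0,\dots,0)$ and apply the sub-mean inequality to $\log\|(F_1,\dots,F_l)/t\|^2$.

**Step 1: the forms.** For sufficiently divisible $m$, the sheaf $f_*\mathcal O(m(K_{\mathcal X/\mathcal M}+\mathcal B))$ is locally free of some rank $N$ and commutes with base change. (We may assume $\mathcal M$ connected.) Its determinant $\lambda$ is ample on $M$ [Fu, KP, PX]. Choose $b$ so that $\lambda^b$ descends to a very ample bundle $A$, and use $A$ to embed $M$ in $\mathbb P^l$. Any two Fubini–Study metrics on $M$ are comparable, so we may use this one.

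Let $\mathcal X^N$ be the $N$-th fibre power, of relative dimension $n'$. Let $L_0$ be its $m$-th relative log canonical bundle. The formula
$$e_1\wedge\dots\wedge e_N\longmapsto\det\big(e_i(x_j)\big)\tag{5.2}$$
defines a section $\delta$ of $L_0\otimes\lambda^{-1}$. It is not identically zero on any fibre, because the $e_i$ are linearly independent there.

For suitable $a,c>0$, the bundle $L_0^a\otimes A^c$ descends to an ample bundle on the coarse space of $\mathcal X^N$. After replacing it by a power, we can choose finitely many sections $\sigma_j$ whose common zero set is exactly $W\subset\mathcal X^N$. Put $q=m(a+b(c+1))$ and
$$s_j=\sigma_j\,\delta^{\,b(c+1)}\in H^0\big(\mathcal X^N,\,L_0^{q/m}\otimes A^{-1}\big).$$
Every $s_j$ vanishes on $W$. On each fibre, some $s_j$ is not identically zero.

**Step 2: two-sided bounds.** Give $A^{-1}$ its tautological metric. For $p\in M$, let $I_j(p)$ be the integral of $\|s_j\|^{2/q}\mu_p$ over the fibre. The function $\max_jI_j$ is positive and lower semicontinuous on the compact space $M$. It is bounded above by Proposition 3.2. So there are constants with
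$$0<C_0\le\max_jI_j\le C_1\quad\text{on }M.$$

**Step 3: the estimate.** Let $\gamma:\Delta\to\mathcal M$ be equisingular, and write $g=[F]$. Choose $j$ with $I_j(g(0))\ge C_0$. Since $F$ is a frame of $g^*A^{-1}$, we can write $\gamma^*s_j=s\otimes F$. The form $s$ is tame by Proposition 4.1, and $I_j\circ g=u\,\|F\|^{2/q}$.

Apply Theorem 2.2 with $v=\frac1q\log\|F\|^2-\log C_1$. It gives
$$\mathrm M_r(\log\|F\|^2)-\log\|F(0)\|^2\le q\Big(\log\frac{C_1}{C_0}+n'\log\frac1{1-r^2}+\log\binom{2n'}{n'}\Big).$$
With $r=1/2$, inequality (5.1) bounds $\|g'(0)\|$ independently of $\gamma$.

**Step 4: the embedding.** Composing with automorphisms of $\Delta$ shows that coarse maps of equisingular discs are uniformly Lipschitz for the Poincaré metric. So a chain of discs in $U$ of Kobayashi length $\ell$ gives a path whose image in $M$ has length at most $C'\ell$.

Let $p\ne p'$ be points of $\overline U$. Choose a neighbourhood $O$ of $p$ with $p'\notin\overline O$, whose boundary misses the finite set $g^{-1}(g(p))$. The compact set $g(\partial O)$ has positive distance from $g(p)$. Every path from a point near $p$ to a point near $p'$ crosses $\partial O$. This bounds $\ell$ from below. ∎

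## 6. Proof of Theorem B

**One variable.** Let $\gamma:\Delta^*\to\mathcal M$ be equisingular. Theorem A, applied to the universal cover, gives
$$\|g'(z)\|\le\frac{C}{|z|\log(1/|z|)} .$$
So the area of $g$ on $0<|z|<r$ is at most $C'/\log(1/r)$. A holomorphic curve of finite area in $\mathbb P^l$ extends across a puncture [MS, Theorem 4.1.2]. Hence $g$ extends to $\Delta$.

There is also a constant $\hbar>0$ such that a holomorphic map to $\mathbb P^l$ from a disc of radius $r$, of area less than $\hbar$, has derivative at most $C''/r$ at the centre [MS, Lemma 4.3.1]. It follows that there are $r_0,C_2>0$, **independent of $\gamma$**, with
$$\|g'(z)\|\le C_2\qquad\text{for }|z|<r_0.\tag{6.1}$$

**Part (1).** We may assume $V=\Delta^d$ and $\Sigma=\{z_1\cdots z_a=0\}$. Almost every line parallel to a given coordinate axis misses $Z$, since the projection of $Z$ to $\Delta^{d-1}$ has measure zero. Apply (6.1) on these lines. By continuity, all partial derivatives of $g$ are bounded by $C_2$ on the polydisc of radius $r_0$, outside $\Sigma\cup Z$.

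A general real segment misses $\Sigma\cup Z$. So $g$ is Lipschitz there for the Euclidean distance, and extends continuously. The extension is holomorphic by Riemann's theorem.

**Parts (2) and (3).** Over a neighbourhood of $g(0)$, the stack is a quotient $[O/G]$, where $G$ is finite and $O$ is an analytic subset of a bounded domain. After shrinking the polydisc, $\gamma$ is given by a $G$-torsor on $\Delta^d\setminus(\Sigma\cup Z)$ with an equivariant map to $O$.

The fundamental group of this complement is $\mathbb Z^a$. Let $e$ be a common multiple of the orders of the stabilizers of $\mathcal M$. The substitution $z_i=w_i^e$ for $i\le a$ trivializes the torsor. The resulting map to $O$ is bounded, so it extends holomorphically. The extension takes values in $O$, because $O\to O/G$ is proper and the coarse map extends. This proves (2).

Under the hypothesis of (3), the monodromy around each component of $\Sigma$ is already trivial, so no substitution is needed. The local extensions glue uniquely, because $\mathcal M$ has finite diagonal and $V$ is normal.

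**Algebraicity.** Let $V$ be a normal variety and $\gamma$ a holomorphic map from $V$ to an equisingular stratum. Apply (1) to an snc compactification of the smooth locus of $V$. By Chow's theorem $g$ is rational. Being holomorphic, it is a morphism.

Let $\mathcal V$ be the normalization of $(V\times_M\mathcal M)_{\rm red}$. It is a gerbe over a dense open subset of $V$. The map $\gamma$ gives a finite holomorphic section $V\to\mathcal V$, which is étale over that subset. By the Riemann existence theorem and normalization, it comes from a finite algebraic morphism $V'\to\mathcal V$. The morphism $V'\to V$ is an analytic isomorphism, hence an algebraic one. So $\gamma$ is algebraic. ∎

## 7. Proof of Theorem C

We may assume $\mathcal S$ irreducible. Choose $\nu\ge2$ such that the plurigenus $N=h^0(\nu K)$ of the fibres is positive. By invariance of plurigenera, $f_*\omega^\nu$ is locally free and commutes with base change. Let $\lambda$ be its determinant. Formula (5.2) defines a continuous metric on $\lambda$ by
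$$\|e\|^{2/\nu}=\int_{X_p^N}|\delta(e)|^{2/\nu}.$$

**Step 1: positivity.** Take a finite surjective cover of $\mathcal S$ by a reduced quasi-projective scheme, and apply [Vi, Theorems 1 and 2]. This gives a reduced projective scheme $Q$, a dense open subset $Q_0$ finite and surjective over $\mathcal S$, and a nef vector bundle $\mathcal F$ on $Q$ extending $f_*\omega^\nu$. It has the following property. For every smooth projective curve $C\to Q$ meeting $Q_0$, the pullback of $\mathcal F$ is the direct image of $\omega^\nu_{X_C/C}$ for a smooth projective model $X_C$.

These properties survive replacing $Q$ by the closure of the graph of $Q_0\to\mathbb P^l$. So we may assume that $\mathcal O(1)$ pulls back to a bundle $A$ on $Q$. We write $\lambda=\det\mathcal F$ on $Q$ as well.

Let $V\subset Q$ be a subvariety meeting $Q_0$. By [AK, Theorem 0.3] there are a smooth projective alteration $\xi:T\to V$, an snc divisor $\Sigma\subset T$, and a weakly semistable model $f':X'\to T$ of the family. Thus $f'$ is flat and toroidal with reduced fibres, and $X'$ is Gorenstein with canonical singularities. We have
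$$f'_*\omega^\nu_{X'/T}=\xi^*\mathcal F.\tag{7.1}$$
Indeed, both sheaves are reflexive and agree on a dense open set. They agree in codimension one by the curve property, applied to a general complete intersection curve in $T$.

The family over $V$ has maximal variation, because its moduli map is quasi-finite. So $\det f'_*\omega^\nu_{X'/T}$ is big. This is [Ka, Theorem 1.1] for some exponent, and [Vi, Theorem 2(iv)], applied over a dense open set, gives it for our $\nu$.

Thus $\lambda$ is nef, and it is big on every subvariety meeting $Q_0$. The augmented base locus of a nef bundle on a projective scheme is the union of the subvarieties on which it is not big [Bi1, Theorem 1.4]. So this locus misses $Q_0$.

Let $\mathcal I$ be the ideal of $Q\setminus Q_0$. Choose a very ample $H$ such that $H\otimes A^{-1}\otimes\mathcal I$ is globally generated. Then choose $k$ such that $\lambda^k\otimes H^{-1}$ has no base point on $Q_0$. Multiplying sections, we obtain finitely many
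$$\sigma_j\in H^0(Q,\lambda^k\otimes A^{-1})$$
whose common zero set is exactly $Q\setminus Q_0$. The function $\psi=\log\sum\|\sigma_j\|^2$ is finite and continuous on $Q_0$.

**Step 2: $\psi$ is bounded above.** Take $V$ to be a component of $Q$, with $T$ and $X'$ as above. Let $e_1,\dots,e_N$ be a local frame of $\xi^*\mathcal F$, and let $h$ be a local equation of $\Sigma$.

Since $f'^*\Sigma$ is reduced, (7.1) shows that each $e_i$ is a holomorphic relative log pluricanonical form on a toroidal resolution of $X'$. As such it vanishes along the horizontal boundary, because it has no poles on the general fibre. The function $h$ vanishes along the rest of the boundary. By Lemma 3.1 with $J=\emptyset$, the fibre integrals of $|e_i|^{2/\nu}$ are $O(|h|^{-\varepsilon})$ for every $\varepsilon>0$. Expanding the determinant gives the same bound for $u=\|e_1\wedge\dots\wedge e_N\|^{2/\nu}$.

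The divisor $\Sigma$ may meet $\xi^{-1}(Q_0)$, so this bound must be improved. After blowing up $T$, we may work on a unit polydisc in which
$$\xi^{-1}(Q\setminus Q_0)=\{t_1\cdots t_a=0\},\qquad u\le C_\varepsilon|t_1\cdots t_d|^{-\varepsilon}.$$
Let $|p_i|<1/2$ for all $i$, with $p_1\cdots p_a\ne0$. The original family is smooth over the disc
$$z\mapsto(p_1,\dots,p_a,\ p_{a+1}+z/2,\dots,p_d+z/2).$$
Apply Theorem 2.2 on this disc to $\delta(e_1\wedge\dots\wedge e_N)$, with $r=1/2$ and $v=\varepsilon\log|t_1\cdots t_d|-\log C_\varepsilon$. Since $\mathrm M_{1/2}(\log|p_i+z/2|)\ge\log\frac14$, we get
$$u(p)\le C'_\varepsilon|p_1\cdots p_a|^{-\varepsilon}.$$
Each $\sigma_j$ is divisible by $t_1\cdots t_a$, so $\|\sigma_j\|^2\le C|t_1\cdots t_a|^2u^{k\nu}$. This is bounded for small $\varepsilon$. By compactness of $T$, there is $C_1$ with $\psi\le C_1$ on $Q_0$.

**Step 3: the estimate.** Let $\gamma:\Delta\to\mathcal S$ have $g=[F]$ and $g(0)\in K$. Choose a frame $e$ of $\gamma^*\lambda$, and put $u=\|e\|^{2/\nu}$. The form $\delta(e)$ is tame, because the family is smooth.

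Normalizing a component of $\Delta\times_{\mathcal S}Q_0$ gives a finite branched cover $p:R\to\Delta$ with a map $R\to Q_0$. On $R$, write $\sigma_j=c_j\,p^*(e^k\otimes F)$, and set
$$w(t)=\max_{p(y)=t}\log\sum_j|c_j(y)|^2.$$
This function is continuous, and subharmonic off the branch values. So it is subharmonic on $\Delta$.

The preimage of $K$ in $Q_0$ is compact, so $\psi$ has a lower bound $C_0$ there. Hence
$$k\nu\log u+w+\log\|F\|^2$$
is at most $C_1$ on $\Delta$ and at least $C_0$ at the origin. Apply Theorem 2.2 with $r=1/2$ and $v=(w+\log\|F\|^2-C_1)/(k\nu)$. Since $\mathrm M_{1/2}(w)\ge w(0)$, we obtain
$$\mathrm M_{1/2}(\log\|F\|^2)-\log\|F(0)\|^2\le C_1-C_0+C_3,$$
where $C_3$ does not depend on $\gamma$. Now (5.1) gives $\|g'(0)\|\le C_K$.

Finally, this bound gives a positive lower bound for the length of any chain of discs that starts at a given point and leaves a given compact neighbourhood of it. So the Kobayashi pseudodistance separates points. ∎

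## 8. Proof of Corollary D

**Part (1).** The scheme $\operatorname{Hom}(C,U)$ is of finite type. In the semiample case this is the boundedness theorem of Viehweg–Zuo and Ascher–Taji; see [JSZ, Theorem 2.2].

In the equisingular case, use Zariski's main theorem to choose a compactification $\overline U$ finite over $M$. Remove points from $C$ to make it hyperbolic. Theorem A then bounds the degree of any $C\to U\to M$ by a constant times the Poincaré area of $C$. This gives finite type.

We finish with the Liouville argument of [JLSZ]. Let $\mathcal H$ be a reduced irreducible component of the scheme of maps sending $c$ to $x$. By Theorem A or C, all these maps send one fixed small disc about $c$ into one fixed bounded chart about $x$. For $z$ in that disc, the coordinates of evaluation at $z$ are bounded holomorphic functions on the variety $\mathcal H$. So they are constant. All maps in $\mathcal H$ therefore agree, and $\mathcal H$ is a point.

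**Part (2).** Let $V$ be the variety, with $\dim V>0$. Let $\overline V$ be a smooth projective compactification with snc boundary $\Sigma$. By Theorem B, $g$ extends to $\overline V$, and $H=g^*A$ is big.

Choose a section $s_j$ from §5 that is nonzero on the general fibre over $V$. Its $q$-fold exterior product $s$ lives on the $qN$-th fibre power and vanishes on $W$. Off $W$ it is a section of $(K\otimes H^{-1})^q$, where $K$ is the relative canonical bundle.

Take its $q$-th root cover, compactify, and resolve. Outside a divisor $E\subset V$, the primitive middle cohomology gives a polarized variation of Hodge structure with Higgs bundle $(\mathcal E,\theta)$. The root of $s$ gives a nonzero map $\eta:H\to\mathcal E$.

Discard a subset of codimension two in $\overline V$, so that $\Sigma+\overline E$ is smooth. Extend $\mathcal E$ canonically, with residues in $[0,1)$. By Schmid's norm estimates, sections of bounded Hodge norm extend holomorphically. So $\eta$ extends, by Proposition 3.2, and we obtain
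$$\theta^k\eta:H\longrightarrow\mathcal E\otimes\operatorname{Sym}^k\Omega^1_{\overline V}\big(\log(\Sigma+\overline E)\big).$$

We claim these maps have no poles along $E$. Near a general point of $E$, let $\partial$ be a constant vector field transverse to $E$. By Proposition 4.1 and the proof of Lemma 2.3, $\theta_\partial^k\eta$ has locally bounded Hodge norm on each integral disc of $\partial$. Hence it has no pole. The tensors $\partial^k$ span $\operatorname{Sym}^kT_V$, which proves the claim.

The rest is the Viehweg–Zuo argument. Take $k$ maximal with $\theta^k\eta\ne0$. We get a nonzero map
$$H\otimes(\ker\theta)^\vee\longrightarrow\operatorname{Sym}^k\Omega^1_{\overline V}(\log\Sigma).$$
The sheaf $(\ker\theta)^\vee$ is weakly positive [Zu; VZ1, §4]. So the image has big determinant, and in particular $k\ge1$. By Campana–Păun [CP], if a positive tensor power of $\Omega^1_{\overline V}(\log\Sigma)$ has a subsheaf with big determinant, then $K_{\overline V}+\Sigma$ is big. ∎

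## References

[ADK] D. Abramovich, J. Denef, K. Karu, *Weak toroidalization over non-closed fields*, Manuscripta Math. 142 (2013).

[AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).

[Bi1] C. Birkar, *The augmented base locus of real divisors over arbitrary fields*, Math. Ann. 368 (2017).

[Bi2] C. Birkar, *Moduli of algebraic varieties*, arXiv:2211.11237.

[Bo] A. Borel, *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem*, J. Differential Geom. 6 (1972).

[BPW] B. Berndtsson, M. Păun, X. Wang, *Algebraic fiber spaces and curvature of higher direct images*, J. Inst. Math. Jussieu 21 (2022).

[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

[De] Y. Deng, *On the hyperbolicity of base spaces for maximally variational families of smooth projective varieties*, with an appendix by D. Abramovich, J. Eur. Math. Soc. 24 (2022).

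[dJO] A. J. de Jong, F. Oort, *On extending families of curves*, J. Algebraic Geom. 6 (1997).

[DLSZ] Y. Deng, S. Lu, R. Sun, K. Zuo, *Picard theorems for moduli spaces of polarized varieties*, arXiv:1911.02973.

[Fu] O. Fujino, *Semipositivity theorems for moduli problems*, Ann. of Math. 187 (2018).

[JLSZ] A. Javanpeykar, S. Lu, R. Sun, K. Zuo, *Finiteness of pointed maps to moduli spaces of polarized varieties*, arXiv:2310.06784.

[JSZ] A. Javanpeykar, R. Sun, K. Zuo, *The Shafarevich conjecture revisited: Finiteness of pointed families of polarized varieties*, arXiv:2005.05933.

[Ka] Y. Kawamata, *Minimal models and the Kodaira dimension of algebraic fiber spaces*, J. Reine Angew. Math. 363 (1985).

[Ko] J. Kollár, *Families of Varieties of General Type*, Cambridge University Press, 2023.

[KP] S. Kovács, Zs. Patakfalvi, *Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension*, J. Amer. Math. Soc. 30 (2017).

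[Ma] D. Massey, *Singularities and enriched cycles*, Pacific J. Math. 215 (2004).

[MB] L. Moret-Bailly, *Un théorème de pureté pour les familles de courbes lisses*, C. R. Acad. Sci. Paris 300 (1985).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[Pa] S. G. Park, *Viehweg hyperbolicity for Whitney equisingular families with Gorenstein rational singularities*, arXiv:2210.03160.

[PS] M. Popa, C. Schnell, *Viehweg's hyperbolicity conjecture for families with maximal variation*, Invent. Math. 208 (2017).

[PX] Zs. Patakfalvi, C. Xu, *Ampleness of the CM line bundle on the moduli space of canonically polarized varieties*, Algebr. Geom. 4 (2017).

[Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sc] G. Schumacher, *Moduli of canonically polarized manifolds, higher order Kodaira–Spencer maps, and an analogy to Calabi–Yau manifolds*, arXiv:1702.07628.

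[Sh] J. Shentu, *Stratified hyperbolicity of the moduli stack of stable minimal models, II: Big Picard theorem and the stratified Brody hyperbolicity*, arXiv preprint, 2025.

[TY] W.-K. To, S.-K. Yeung, *Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds*, Ann. of Math. 181 (2015).

[Vi] E. Viehweg, *Compactifications of smooth families and of moduli spaces of polarized manifolds*, Ann. of Math. 172 (2010); numbering as in arXiv:math/0605093.

[VZ1] E. Viehweg, K. Zuo, *Base spaces of non-isotrivial families of smooth minimal models*, in *Complex Geometry (Göttingen, 2000)*, Springer, 2002.

[VZ2] E. Viehweg, K. Zuo, *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003).

[WW] C. Wei, L. Wu, *Hyperbolicity for log smooth families with maximal variation*, Int. Math. Res. Not. (2023).

[Zu] K. Zuo, *On the negativity of kernels of Kodaira–Spencer maps on Hodge bundles and applications*, Asian J. Math. 4 (2000).
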